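# The least singular value of sparse random graphs: optimal order and the main cause of singularity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Following Basak and Rudelson [BR], let $A$ be an $n\times n$ zero-one matrix from one of three models.

- **(S)** $A$ is the adjacency matrix of the undirected graph $G(n,p)$.
- **(I)** The entries are i.i.d. $\mathrm{Ber}(p)$. This is the bipartite model.
- **(O)** The diagonal is zero, and the pairs $(A_{ij},A_{ji})$, $i<j$, independently equal $(1,0),(0,1),(0,0)$ with probabilities $p,p,1-2p$. This is the directed model.

Let $\Omega_0$ be the event that $A$ has a zero row or column.

### Previous results

The main theorem of [BR] states that, for $np\ge\log(1/p)$ and $p\le1/2$,
$$
\mathbb P\Big(s_{\min}(A)\le c\varepsilon\, e^{-C\frac{\log(1/p)}{\log (np)}}\sqrt{p/n},\ \Omega_0^c\Big)\le \varepsilon^{1/5}+C(np)^{-1/4}. \tag{1}
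$$
In (I) the right side improves to $\varepsilon+n^{-c}$. Near the threshold, (1) loses a factor $n^{C/\log\log n}$ against von Neumann's prediction for the condition number.

For independent entries and polynomially large $np$, the scale $\sqrt{p/n}$ is known [BR17, CL]. In (I), the asymptotic $\mathbb P(\det A=0)\sim\mathbb P(\Omega_0)$ is due to Litvak–Tikhomirov [LT], Huang [H] and Jain–Sah–Sawhney [JSS]. The sparse singular value bounds in [LT, H] are at scales below $\sqrt{p/n}$. The same asymptotic for symmetric matrices is stated as an open problem in [BR].

In (S), the bulk universality theorem of Henheik and Knowles [HK] gives the order $\sqrt{p/n}$ when $(\log n)^{2+\kappa}\le np\le n^{1-\kappa}$, for fixed $\varepsilon$ and with error $o(1)$. The rank is described with probability $1-o(1)$ in [GKSS]. Much smaller errors are known for denser symmetric matrices: see [W] for $p\ge n^{-c}$, [CJMS] for centered Wigner matrices, [LYY] for fixed $p$, and [OAI] for sharp exponential rates for sign matrices. I know of no earlier result giving the optimal scale at $np\asymp\log n$ in any of the three models, or the asymptotic singularity probability of, say, $G(n,2\log n/n)$.

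### New results

Put $D=\min(np,n^{1/50})$. Throughout, $0<p\le1/2$. In (O) we assume $p\le p_0$, where $p_0>0$ is an absolute constant.

**Theorem 1.** For each $\alpha\in(0,1)$ there are $C,c>0$ such that, in all three models and for all $\varepsilon\ge0$,
$$
\mathbb P\big(s_{\min}(A)\le\varepsilon\sqrt{p/n},\ \Omega_0^c\big)\le C\varepsilon+C\sqrt\varepsilon\,e^{-cD}+Cne^{-(2-\alpha)D}.
$$
In (I) and (O) the middle term can be omitted.

The scale is optimal.

**Theorem 2.** In (S) and (I), and in (O) if $np\le\sqrt n$, for all $t\ge0$,
$$
\mathbb P\big(s_{\min}(A)\ge t\sqrt{p/n}\big)\le Ce^{-ct}+Cne^{-(2-\alpha)D}.
$$

**Corollary 3.** The following hold in all three models.

(a) If $np\ge\log(1/p)$, then each of the events
$$\{s_{\min}\le\varepsilon\sqrt{p/n}\}\cap\Omega_0^c,\qquad \{s_2/s_{\min}\ge n/\varepsilon\}\cap\Omega_0^c$$
has probability at most $C\varepsilon+Ce^{-cD}\le C\varepsilon+Cn^{-c'}$.

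(b) If $np\le n^{1/50}$, then $\mathbb P(\det A=0)=(1+o(1))\mathbb P(\Omega_0)$. If also $np-\log n\to\infty$, then $G(n,p)$ is singular with probability $(1+o(1))\,n(1-p)^{n-1}$.

Part (a) removes the $n^{o(1)}$ loss from (1), replaces $\varepsilon^{1/5}$ by $\varepsilon$, and makes the error polynomially small. It proves von Neumann's prediction, for the modified condition number of [BR], up to a constant. Part (b) solves the open problem for $np\le n^{1/50}$. I do not obtain (b) for larger $p$, and the exponent $1/50$ is not optimized.

### Method

The proof has three main steps.

1. A weak local law at zero energy, valid down to the scale $C/n$, delocalizes almost-null vectors.
2. A Fourier argument with a random sample of coordinates treats the rows of a symmetric matrix as if they were independent. This excludes arithmetic structure.
3. Evaluating the resolvent at a random real energy gives the linear dependence on $\varepsilon$ in (S).

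Several ingredients are borrowed. Nets, the distance reduction and the counting of structured vectors come from [RV, Ti]. The multiscale treatment of sparse vectors and the use of private neighbours of light vertices come from [BR17, BR]. Restricting to typical degrees follows [LT], and decoupling follows [CTV, V]. The random sample resembles the fingerprints of [CMMM]. Bootstrapping the resolvent is standard; see [ADK] for critical graphs.

## 2. Set-up

Write $d=np$ and $\sigma^2=d(1-p)$. We may assume that $n$ is large and $d\ge\frac12\log n$, since otherwise both theorems are trivial. Thus $n\le e^{2D}$. An event is *negligible* if its probability is $O(e^{-4D})$. The *sparse case* is $d\le n^{1/25}$. In the remaining *dense case*, $d\ge D^2$. Constants may depend on $\alpha$ unless called absolute.

The law of $A$ is invariant under transposition and under simultaneous permutations of rows and columns. For $S\subset[n]$, the entries $A_{ij}$ with $i\in S$, $j\notin S$ are i.i.d. Let $A'$ be $A$ without its first row, and let $J$ be the all-ones matrix.

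It is proved in [BR] that $\mathbb P(\|A-\mathbb EA\|\ge C\sqrt d)\le1/n$ when $d\ge\frac12\log n$. Now $\|A-pJ\|$ is a convex 1-Lipschitz function of independent blocks of diameter at most $\sqrt2$. By Talagrand's inequality [Ta], it exceeds its median by $t$ with probability at most $2e^{-t^2/8}$. Hence, for an absolute $C_0\ge1$,
$$
\|A-pJ\|\le C_0\sqrt d \tag{2}
$$
outside a negligible event. Under (2), every row and column has at most $4C_0^2d$ ones.

We use two elementary Fourier bounds. The first is
$$
|1-q+qe^{\mathrm i\phi}|\le1-q(1-q)(1-\cos\phi). \tag{3}
$$
The second is Esseen's inequality: for a random $Y\in\mathbb R^k$ and an indicator $\chi$,
$$
\mathbb P(\chi=1,\ \|Y\|\le b/R)\le C^ke^{b^2}R^{-k}\int_{[-R/2,R/2]^k}|\mathbb E\chi e^{\mathrm i\langle\xi,Y\rangle}|\,d\xi. \tag{4}
$$
To see (4), note that $K(u)=\int_{-1/2}^{1/2}(1-2|t|)e^{-t^2/2+\mathrm itu}dt$ is a Fejér kernel convolved with a Gaussian. So $K(u)\ge ce^{-u^2}$, and we may expand $\mathbb E\chi\prod_iK(RY_i)$.

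### The graph

In (S), let $\Gamma$ be the graph itself. It has one *side*, opposite to itself. In (I) and (O), let $\Gamma$ be the bipartite graph whose sides are the rows and the columns. Let $H$ be $\sigma^{-1}$ times the adjacency matrix of $\Gamma$. Then $s_{\min}(A)=\sigma\min|\operatorname{spec}H|$.

By Chernoff's bound, fix $\delta\in(0,1/10)$ such that, for $n'\ge n-n^{3/4}-3$,
$$
\mathbb P(\mathrm{Bin}(n',p)\le2\delta d)\le\pi_0:=e^{-(1-\alpha/4)d}\le n^{-3/8}.
$$
A vertex is *light* if its degree is at most $\delta d$, and *heavy* otherwise. Put $\ell_0=n^{3/4}$ in the sparse case and $\ell_0=0$ in the dense case. Define three events:

- $\mathcal N$: (2) holds, and each side has at most $\ell_0$ vertices of degree at most $2\delta d$.
- $\mathcal C$: no vertex is isolated, and no two light vertices have a common neighbour.
- $\mathcal E=\mathcal N\cap\mathcal C$.

The degree condition in $\mathcal N$ fails with probability at most $2\binom ns\pi_0^s\le e^{-s}$, where $s=\lceil n^{3/4}\rceil$, in the sparse case. It fails with probability at most $2n\pi_0$ in the dense case. So $\mathcal N^c$ is negligible. Two light vertices share a neighbour with probability at most $2n^3p^2\pi_0^2$. Therefore
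$$
\mathbb P(\Omega_0^c\setminus\mathcal E)\le Cne^{-(2-\alpha)D}. \tag{5}
$$

### Spread vectors

For $0\ne v\in\mathbb R^n$, put $\bar v=\sqrt n\,v/\|v\|$. Call $v$ *spread* if each of $[\nu,1/\nu]$ and $[-1/\nu,-\nu]$ contains at least $\nu n$ coordinates of $\bar v$.

**Lemma 4.** There is an absolute $\nu\in(0,1/2)$ such that, outside a negligible event, every unit vector $v$ with $\|v\|_\infty\le d^8/\sqrt n$ and $\|A'v\|\le\nu\sqrt d$ is spread.

*Proof.* We choose small absolute constants $a,a',\nu$ in this order. Put $t_j=d^{8-j/4}/\sqrt n$ for $0\le j\le31$, and $t_{32}=(a'n)^{-1/2}$. Let $v^{[j]}$ keep only the coordinates of $v$ of modulus at most $t_j$. We show by induction that $\|v^{[j]}\|\ge a^j$. This is clear for $j=0$.

Fix $j\le31$, and put $k=t_{j+1}^{-2}\le a'n$ and $r=a^j/2$. Let $\mathcal U$ be the set of $u$ with $\|u\|\le1$, $|\operatorname{supp}u|\le k$ and $\|u^{[j]}\|\ge r$. If the step from $j$ to $j+1$ fails, then $v-v^{[j+1]}\in\mathcal U$, and in particular $k\ge1$. Approximate this vector from an $a^{j+1}$-net of $\mathcal U$. Under (2) we obtain a net point $u$ and $b\in n^{-1}\mathbb Z$, $|b|\le\sqrt n$, with
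$$
\|A'u-b\mathbf 1\|\le Ca^{j+1}\sqrt d. \tag{6}
$$
There are at most $\exp(C_ak\log(en/k))$ pairs $(u,b)$.

Fix one pair, and put $s=\max(t_j,\sqrt p)$. The variables $(Au)_i$, $i\notin\operatorname{supp}u\cup\{1\}$, are independent, and there are at least $n/2$ of them. With $g$ a standard Gaussian,
$$
\mathbb E e^{-((Au)_i-b)^2/2s^2}\le\mathbb E_g\prod_l|1-p+pe^{\mathrm igu_l/s}|\le e^{-cpr^2/s^2}.
$$
The last step uses (3) on $\{1\le|g|\le2\}$ for the coordinates of $u^{[j]}$, and $pr^2/s^2\le1$. For small $a$, Markov's inequality bounds the probability of (6) by
$$\exp(-cr^2d/s^2)\le\exp(-cr^2\min(k\sqrt d,n)).$$
Since $\log(en/k)\le C\log d$ and $k\le a'n$, this beats the number of pairs when $a'$ is small. The total is negligible because $k\sqrt d\ge\max(\sqrt d,nd^{-16})\ge n^{1/33}$.

Consequently $\|v\|_1\ge\|v^{[32]}\|^2/t_{32}\ge c\sqrt n$. Also (2) and the bound on $\|A'v\|$ give $|\sum v_l|\le C\sqrt{n/d}$. So the positive and negative parts of $\bar v$ each have $\ell^1$ norm at least $c'n$. Coordinates with modulus outside $[\nu,1/\nu]$ contribute at most $2\nu n$. Cauchy–Schwarz finishes the proof for small $\nu$. ∎

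## 3. Estimates for one row

Put $\gamma=\nu/4$, $p_0=\gamma/(8C_0^2)$, $\delta_1=\gamma\delta/4$ and $c_0=\gamma/16$.

A random vector $x$ is *fresh* on a set $U$, $|U|\ge\gamma n$, if it vanishes off $U$ and has i.i.d. $\mathrm{Ber}(q)$ entries on $U$, where $p/2\le q\le\min(2p,1/2)$. Write $\chi(x)=\mathbf 1\{\|x\|_1\ge\delta_1d\}$. Chernoff's bound gives $\mathbb P(\chi(x)=0)\le e^{-c_0d}$.

Given $\Gamma-i$, the neighbourhood vector of $i$ is fresh with $|U|\ge(1-\gamma)n$, provided the degrees of $\Gamma-i$ are at most $4C_0^2d$. For a row $i$ in (O), this holds with $U=\{j\ne i:A_{ji}=0\}$ and $q=p/(1-p)$.

**Lemma 5.** There is $\beta\in(0,1/2)$ with the following property. Let $x$ be fresh on $U$, let $\theta$ be a real vector, and put $F=|\operatorname{avg}_{j\in U}e^{\mathrm i\theta_j}|$. Then
$$|\mathbb E\chi(x)e^{\mathrm i\langle\theta,x\rangle}|\le2e^{-c_0d(1-F)}.$$
If $F\le\beta$, the left side is also at most $e^{-30D}$.

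*Proof.* The first bound follows from (3) and the bound on $\mathbb P(\chi=0)$. It implies the second in the dense case.

In the sparse case write $P(w)=\prod_{j\in U}(1-q+qwe^{\mathrm i\theta_j})=\sum_kb_kw^k$. For $|w|=1/\beta$, apply $1+u\le e^u$ to the squared modulus of each factor. This gives
$$|P(w)|\le\exp\big(q|U|F/\beta+q^2|U|/2\beta^2\big)\le e^{3d}.$$
Hence $|b_k|\le e^{3d}\beta^k$. Our expectation is $\sum_{k\ge\delta_1d}b_k$, which has modulus at most $e^{-30d}$ for small $\beta$. ∎

**Lemma 6.** Let $x$ be fresh on $U$. Let $M$ be real positive semidefinite, with $\|M\|\le1/\eta$ and $M_{jj}\ge1/4$ for all but $\beta|U|/4$ indices $j\in U$. Then, for every fixed vector $b$,
$$
\mathbb P\big(\chi(x)=1,\ (x-b)^TM(x-b)\le c_1d\big)\le Ce^{-cn\eta}+Ce^{-20D},
$$
where $c_1>0$ is a constant.

*Proof.* We may assume that $n\eta$ is large. Let $g$ be a standard Gaussian vector and put $\theta=sM^{1/2}g$, where $s>0$. The probability is at most
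$$
e^{c_1s^2d/2}\,\mathbb E_g|\mathbb E_x\chi(x)e^{\mathrm i\langle\theta,x\rangle}|. \tag{7}
$$
The map $g\mapsto|U|^{-1/2}(e^{\mathrm i\theta_j})_{j\in U}$ has Lipschitz constant at most $s/\sqrt{\gamma n\eta}$. The same therefore holds for $f=\operatorname{avg}_Ue^{\mathrm i\theta_j}$ and for $\psi=\sqrt{1-|f|^2}$, which is the distance of this vector from the constant vectors. Moreover,
$$0\le\mathbb Ef\le\beta/4+(1-\beta/4)e^{-s^2/8}.$$

First take $s^2=\min(1,n\eta/d)$. The Gaussian Poincaré inequality gives
$$(\mathbb E\psi)^2=1-(\mathbb Ef)^2-\operatorname{Var}f-\operatorname{Var}\psi\ge cs^2.$$
By Gaussian concentration, $1-|f|\ge cs^2$ except with probability $e^{-cn\eta}$. For small $c_1$, Lemma 5 bounds (7) by $3e^{-c\min(d,n\eta)}$.

This suffices unless $d\le n\eta$ and $d\le CD$. In that case take $s$ to be a constant large enough that $\mathbb Ef\le\beta/2$. Then $|f|\le\beta$ except with probability $4e^{-cn\eta}$. So (7) is at most $e^{c_1s^2d/2}(e^{-30D}+4e^{-cn\eta})$, which suffices for small $c_1$. ∎

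## 4. A local law down to the microscopic scale

In this section assume $d\le\sqrt n$ in (O). Let $G=G(z)=(H-z)^{-1}$, with $z=\mathrm i\eta$. Let $H^{(T)}$ be the minor with the vertices of $T$ removed, and let $G^{(T)}$ be its resolvent, extended by zeros. With $x$ the neighbourhood vector of $i$, the standard identities are
$$
G_{ii}=\frac{-1}{z+\sigma^{-2}x^TG^{(i)}x},\qquad G^{(i)}_{jk}=G_{jk}-\frac{G_{ji}G_{ik}}{G_{ii}},\qquad\|Ge_j\|^2=\frac{\operatorname{Im}G_{jj}}\eta. \tag{8}
$$
They imply
$$
\sum_j|G_{jj}-G^{(T)}_{jj}|\le\frac{|T|}\eta,\qquad|\partial_\eta G_{jk}|\le\frac{(\operatorname{Im}G_{jj}\operatorname{Im}G_{kk})^{1/2}}\eta. \tag{9}
$$
In particular, $|G_{jj}|$ and $\operatorname{Im}G_{jj}$ change by a factor of at most $\eta'/\eta$ between $\mathrm i\eta$ and $\mathrm i\eta'$, for $\eta\le\eta'$.

Let $m$ be the average of $G_{jj}$ over a side. It does not depend on the side, since $AA^T$ and $A^TA$ have the same spectrum. Put
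$$
m_0=\tfrac{\mathrm i}2\big(\sqrt{\eta^2+4}-\eta\big),\qquad\Lambda(\eta)=\frac1n\sum_j|G_{jj}-m_0|,\qquad\tau=\frac{\beta\gamma}{100}.
$$
For $\eta\le1$ we have $0.6<\operatorname{Im}m_0\le1$.

A *scale* is a power of 2 in $[1/(\tau n),1]$. Let $\eta_*$ be the scale in $[D^2/n,2D^2/n)$. Let $\mathcal L_\eta$ be the event that $\mathcal E$ holds and $\Lambda(\eta')\le\tau$ at all scales $\eta'\ge\eta$. Thus $\mathcal L_2=\mathcal E$.

Call $H^{(i)}$ *$\eta$-good* if $\operatorname{Im}G^{(i)}_{jj}(\mathrm i\eta)\ge1/4$ for all but $6\tau n$ vertices $j$. By (9), if $\Lambda(\eta)\le\tau$ at a scale $\eta$, then every $H^{(i)}$ is $\eta$-good.

**Proposition 7.** At every scale,
$$\mathbb P(\mathcal E\setminus\mathcal L_\eta)\le Ce^{-cn\eta}+Ce^{-4D}.$$
Outside a negligible event, $\mathcal E$ implies $\Lambda(\eta_*)\le\tau$ and $\max_{j,k}|G_{jk}(\mathrm i\eta_*)|\le Cd^3$.

*Proof.* **Step 1: a priori bounds.** Condition on $H^{(i)}$ and apply Lemma 6 to $M=\operatorname{Im}G^{(i)}$. By (8), there is a constant $L\ge4$ such that
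$$
\mathbb P\big(\mathcal L_\eta,\ i\text{ heavy},\ |G_{ii}(\mathrm i\eta)|>L/2\big)\le Ce^{-cn\eta}+Ce^{-20D}. \tag{10}
$$
Discard the negligible event that this occurs for some $i$ and some scale $\eta\ge\eta_*$.

Fix a scale $\eta$, assume $\mathcal L_{2\eta}$, and put $\rho=\max(1,\eta_*/\eta)\le d^2$. Comparison with a larger scale gives $|G_{kk}(\mathrm is)|\le C\rho$ for all heavy $k$ and $s\in[\eta,1]$.

A light vertex $i$ has a neighbour $j$, and all other neighbours of $j$ are heavy. Expanding $G(H-\mathrm is)e_j=e_j$ gives
$$\|Ge_i\|\le2\sigma+\sum_{k\sim j,\,k\ne i}\|Ge_k\|.$$
So $\operatorname{Im}G_{ii}(\mathrm is)\le Cd^2\rho$ for every vertex $i$. Integrating (9) from $\eta$ to 1, and using $\log n\le2d$, we get
$$
\max_{j,k}|G_{jk}(\mathrm i\eta)|\le Cd^3\rho. \tag{11}
$$
In particular, the light vertices contribute at most $C\ell_0d^5=o(n)$ to $\sum_i|G_{ii}|$.

For heavy $i$, considering the largest scale at which $|G_{ii}|>L/2$ gives
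$$
(|G_{ii}(\mathrm i\eta)|-L)_+\le\sum_{\text{scales }\eta'\ge2\eta}L\frac{\eta'}\eta\,\mathbf 1\{|G_{ii}(\mathrm i\eta')|>L/2\}.
$$
Fix a small constant $\zeta>0$. By (10) and Markov's inequality, outside probability $C_\zeta(e^{-cn\eta}+e^{-18D})$ the event $\mathcal L_{2\eta}$ implies
$$
\text{(2)},\qquad\operatorname{Im}(z+m)\ge\tfrac14,\qquad\frac1n\sum_j(|G_{jj}|-L)_+\le\zeta^4. \tag{12}
$$
The middle bound is trivial if $\eta=1$, and otherwise follows from $\Lambda(2\eta)\le\tau$.

It remains to show that (12) and $\Lambda(\eta)>\tau$ hold together with probability at most $Ce^{-cn\eta}$. Summing over scales then proves the first assertion, and (11) gives the second. We may assume that $n\eta$ is large in terms of $\zeta$. Below, $C$ does not depend on $\zeta$.

**Step 2: removing many vertices.** Fix a side $W$, with opposite side $W'$. Let $T\subset W$ have size $\ell=\lfloor\zeta^4n\eta\rfloor$. Write $\tilde G=G^{(T)}$ and $\tilde m=n^{-1}\sum_{j\in W'}\tilde G_{jj}$.

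Under (12) we have $|\tilde m-m|\le\zeta^4$. Moreover, $H^{(T)}$ is *admissible*, meaning that its part of $A-pJ$ has norm at most $C_0\sqrt d$ and $\sum_j(|\tilde G_{jj}|-L)_+\le2\zeta^4n$.

Condition on an admissible $H^{(T)}$. For $i\in T$, let $x$ indicate the neighbours of $i$ outside $T$. We claim that
$$
\mathbb E|\sigma^{-2}x^T\tilde Gx-\tilde m|\le C\zeta^4. \tag{13}
$$
The entries of $x$ are independent. Write $x=\mu+\hat x$ with $\mu=\mathbb Ex$. In (S) and (I), $\mu=p\mathbf 1_{W'\setminus T}$. In (O), $\mu_j=p+O(p^2)$ apart from $O(d)$ zero entries, so $\|\mu-p\mathbf 1_{W'}\|^2\le Cdp^2\le Cp$. We estimate three contributions to $x^T\tilde Gx$.

- *Terms containing $\mu$.* Put $w=\sigma\mathbf 1_{W\setminus T}/|W\setminus T|$. The norm bound gives $\mu=(H^{(T)}-z)w+r$ with $\|w\|,\|r\|\le C\sqrt p$. Hence $\|\tilde G\mu\|\le C\sqrt p/\eta$ and $|\mu^T\tilde G\mu|\le Cp\sqrt d+Cp/\eta$. Also $\mathbb E|\mu^T\tilde G\hat x|\le Cp/\eta$.
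- *Off-diagonal terms.* By (8), $\mathbb E|\sum_{j\ne k}\hat x_j\hat x_k\tilde G_{jk}|^2\le Cp^2\sum_{j,k}|\tilde G_{jk}|^2\le Cd^2/(n\eta)$.
- *Diagonal terms.* Split $(\tilde G_{jj})_j$ into a part bounded by $L$ and a part of $\ell^1$ norm at most $2\zeta^4n$. Use the variance for the first and the triangle inequality for the second. This gives $\mathbb E|\sum_j\hat x_j^2\tilde G_{jj}-\sigma^2\tilde m|\le C\sqrt d+C\zeta^4d$.

Dividing by $\sigma^2$ proves (13).

Call $i\in T$ *exceptional* if $|\sigma^{-2}x^T\tilde Gx-\tilde m|>\zeta$. This has conditional probability at most $C\zeta^3$. In (S) and (I) these events are independent. In (O), each independent pair of entries affects at most two of them. Finner's inequality [F] states that $\mathbb E\prod f_i\le\prod\|f_i\|_2$ if each independent variable affects at most two of the functions $f_i\ge0$. So at least $k=\lceil\zeta\ell\rceil$ vertices are exceptional with probability at most
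$$\binom\ell k(C\zeta^3)^{k/2}\le e^{-\zeta\ell}.$$

**Step 3: averaging over $T$.** By Markov's inequality, outside probability $2\zeta^{-1}e^{-\zeta\ell}$, (12) implies the following on each side: all but a $\zeta$-fraction of the sets $T$ contain fewer than $\zeta\ell$ exceptional vertices.

Put $\phi=-1/(z+m)$, so $|\phi|\le4$. For non-exceptional $i\in T$, (8) gives $|G^{(T\setminus i)}_{ii}-\phi|\le C\zeta$. Now choose $T$ and $i\in T$ uniformly. Given $T\setminus i$, the vertex $i$ is uniform on the rest of $W$. By (9), the average of $|G_{ii}-G_{ii}^{(T\setminus i)}|$ is therefore at most $2\zeta^4$. Hence
$$n^{-1}\sum_i\min(1,|G_{ii}-\phi|)\le C\zeta.$$
The last bound in (12) upgrades this to $n^{-1}\sum_i|G_{ii}-\phi|\le C\zeta$. In particular $|m-\phi|\le C\zeta$.

Finally,
$$(m-\phi)(z+m)=(m-m_0)(m-1/m_0).$$
Here $|m-1/m_0|\ge1$, because $\operatorname{Im}m>0$. Also $|z+m|=|m-1/m_0-m_0|\le2|m-1/m_0|$. Thus $|m-m_0|\le2|m-\phi|$, and $\Lambda(\eta)\le C\zeta\le\tau$ for small $\zeta$. ∎

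**Proof of Theorem 2.** We may assume that $t$ is large and, by monotonicity, that $t\le n$. Choose a scale with $8\eta\le t/n<16\eta$. If $s_{\min}\ge t\sqrt{p/n}$, then $\Omega_0^c$ holds and all eigenvalues of $H$ have modulus at least $8\eta$. The spectral theorem then gives $\operatorname{Im}m(\mathrm i\eta)\le\frac14\operatorname{Im}m(8\mathrm i\eta)$, which contradicts $\mathcal L_\eta$. Apply (5) and Proposition 7. ∎

## 5. Absence of arithmetic structure

Put $R_*=e^{13D}$. Let $\kappa>0$ be a small constant and $N$ a large one, both chosen in Proposition 9. In this section $C$ and $c$ do not depend on $\kappa$ or $N$, although the lower bound on $n$ may.

Let $\mathcal F_R$ consist of the functions
$$f(r)=N^{-1}\sum_{l=1}^Ne^{\mathrm i(t_lr+\phi_l)},\qquad |t_l|\le R,\quad |t_l-t_{l'}|\ge1\ \ (l\ne l'),\quad\phi_l\in[0,2\pi].$$
A spread vector $v$ with $\|v\|^2=n$ is *$R$-structured* if one of the following holds:

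(a) For some $t\in[\nu,R]$ and some $\phi$, at least $n/2$ indices satisfy $|e^{\mathrm i(tv_j+\phi)}-1|\le\kappa$.

(b) For some $f\in\mathcal F_R$, $\operatorname{avg}_j|f(v_j)|\ge\beta/4$.

No vector is $(\nu/2)$-structured. For $R\le2R_*$, the parameter sets in (a) and (b) have $(1/n)$-nets of size $e^{O(ND)}$. Passing to a net changes each function by $O(n^{-1/2})$ on $|r|\le2\sqrt n$.

A finite real family $(w_j)$ is *$R$-regular* if
$$
1-|\operatorname{avg}e^{\mathrm itw_j}|\ge c_\nu\min(t^2,\kappa^2)\quad(|t|\le R),\qquad\operatorname{avg}|f(w_j)|\le\beta/2\quad(f\in\mathcal F_R).
$$
Here $c_\nu>0$ is a sufficiently small absolute constant. Finally, put
$$\omega(r)=\begin{cases}e^{-c_0d(1-r)/8},&r>\beta/2,\\ e^{-15D},&r\le\beta/2.\end{cases}$$
The expectation in Lemma 5 has modulus at most $2\omega(F)$.

**Lemma 8.** Let $R\le R_*$.

(i) Let $v$ be spread and not $R$-structured, with $\|v\|^2=n$. Then $(v_j)_{j\in U}$ is $R$-regular whenever $|U|\ge(1-\nu/2)n$. So is a sample of $\lceil\sqrt n\rceil$ independent uniform coordinates of $v$, with probability $1-o(1)$.

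(ii) Let $(w_j)$ be $R$-regular, let the $\phi_j$ be arbitrary reals, and put $F(t)=|\operatorname{avg}e^{\mathrm i(tw_j+\phi_j)}|$. Then $\{|t|\le R:F(t)>\beta/2\}$ has measure at most $2N$, and
$$\int_{-R/2}^{R/2}\omega(F(t))\,dt\le C/\sqrt d.$$

*Proof.* (i) Each interval in the definition of spread contains at least a $\nu/2$-fraction of the subfamily. For the sample this holds with probability $1-o(1)$. So, for $|t|\le\nu$,
$$1-|\operatorname{avg}e^{\mathrm itv_j}|^2=\operatorname{avg}_{j,k}\big(1-\cos t(v_j-v_k)\big)\ge c\nu^4t^2.$$
For $\nu\le|t|\le R$, the failure of (a) gives $1-|\operatorname{avg}_Ue^{\mathrm itv_j}|\ge\kappa^2/8$. The failure of (b) gives the second condition on $U$. For the sample, Hoeffding's inequality and the parameter nets show that, with probability $1-o(1)$, all these averages are within $o(1)$ of the averages over $[n]$.

(ii) Suppose $F>\beta/2$ at $N$ points of $[-R,R]$ at mutual distance at least 1. Aligning phases produces $f\in\mathcal F_R$ with $\operatorname{avg}|f(w_j)|>\beta/2$, a contradiction. This proves the measure bound.

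Next, $\sqrt{2(1-F(t))}$ is the $L^2$ distance from $(e^{\mathrm i(tw_j+\phi_j)})_j$ to the unimodular constants. So if $1-F\le s$ at both $t$ and $t'$, then $1-|\operatorname{avg}e^{\mathrm i(t-t')w_j}|\le4s$. For $s<c_\nu\kappa^2/4$, the set $\{|t|\le R/2:1-F(t)\le s\}$ thus has diameter at most $C\sqrt s$. The integral is at most
$$C/\sqrt d+2Ne^{-c\kappa^2d}+R_*e^{-15D}\le C'/\sqrt d.\qquad∎$$

**Proposition 9.** The constants $\kappa,N$ can be chosen so that the following holds uniformly over fixed $y\in\mathbb R^{n-1}$ and $|a|\le\sqrt d$. Outside a negligible event, no $R_*$-structured $v$ satisfies
$$A'v-a(v_2,\dots,v_n)\in\mathbb Ry.$$

*Proof.* For $R=2^k\nu/2\le R_*$, $k\ge0$, let $\Sigma_R$ consist of the vectors that are $2R$-structured but not $R$-structured. These $O(D)$ sets cover the $R_*$-structured vectors. Put $h=1/(R\sqrt d)$, and let $\mathcal Z_R$ be a maximal $h$-separated subset of $\Sigma_R$ in the sup norm.

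**Step 1: the size of the net.** The open cubes of side $h$ centered on $\mathcal Z_R$ are disjoint and lie in the ball of radius $2\sqrt n$. Within each cube, the phases in (a) and (b) change by at most $1/\sqrt d$. So, for some parameters in the nets, each point of such a cube has

- at least $n/2$ coordinates in $\{r:|e^{\mathrm i(tr+\phi)}-1|\le2\kappa\}$, or
- at least $\beta n/8$ coordinates in $\{r:|f(r)|\ge\beta/10\}$.

In any unit interval, the first set has measure at most $C\kappa$. The second has measure at most $C\log N/N$, since the integral of $|f|^2$ over the interval is at most $N^{-2}\sum_{l,l'}\min(1,2/|t_l-t_{l'}|)$. The ball meets at most $C^n$ unit lattice cubes. Comparing volumes gives
$$
|\mathcal Z_R|\le(C/h)^n\big(\kappa^{n/2}+(\log N/N)^{\beta n/8}\big). \tag{14}
$$

Suppose (2) holds and $v\in\Sigma_R$ is a solution. Take $u\in\mathcal Z_R$ with $\|u-v\|_\infty\le h$. Then $A'u-a(u_2,\dots,u_n)$ is within $C\sqrt n/R$ of $sy_0+b\mathbf 1$, where $y_0$ is $y$ normalized (or 0) and $|s|,|b|\le n^2$. Rounding $s$ and $b$ to multiples of $1/R$ gives
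$$
\|A'u-w\|\le C\sqrt n/R, \tag{15}
$$
where $w$ belongs to a deterministic list of $e^{o(n)}$ vectors depending on $u$. We show that (15) holds for some $R,u,w$ with probability $O(e^{-n})$.

**Step 2: a product bound.** In the sparse case, let $X=A$ in (I). In the other models, let $X$ have zero diagonal and i.i.d. $\mathrm{Ber}(q)$ entries elsewhere, with $q=p/(2-p)$ in (S) and $q=p/(1-p)$ in (O). Conditioned on $X_{ij}X_{ji}=0$ for all $i,j$, the matrix $X+X^T$ has law (S) in the first case, and $X$ has law (O) in the second. The conditioning event has probability at least $e^{-4d^2}\ge e^{-n}$. At the cost of a factor $e^n$, we may thus replace $A$ in (15) by the unconditioned $X+X^T$ or $X$.

The rows $X_i$ are independent and fresh, on $U_i=[n]$ in (I) and on $U_i=[n]\setminus i$ otherwise. Except with probability $2^ne^{-4n}$, at most $4n/(c_0d)$ of them have $\chi(X_i)=0$. At the cost of a factor $2^n$, fix $I\subset[n]\setminus1$ with $n-|I|\le Cn/d$, and restrict to the event that $\chi_I:=\prod_{i\in I}\chi(X_i)$ equals 1. In the dense case keep $A$, and take $I=[n]\setminus1$ and $\chi_I=1$.

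Fix $u\in\mathcal Z_R$ and a vector $\xi$ supported on $I$. Put $\theta_{ij}=\xi_iu_j+\xi_ju_i$ in (S), and $\theta_{ij}=\xi_iu_j$ otherwise. Let $F_i=|\operatorname{avg}_{j\in U_i}e^{\mathrm i\theta_{ij}}|$. Then
$$
|\mathbb E\chi_Ie^{\mathrm i\langle\xi,Au\rangle}|\le2^n\exp\Big(-\frac{c_0d}2\sum_{i\in I}(1-F_i)-15D\,\#\{i\in I:F_i\le\beta\}\Big). \tag{16}
$$
In the sparse case, $\langle\xi,Au\rangle=\sum X_{ij}\theta_{ij}$, and (16) follows from the geometric mean of the two bounds in Lemma 5.

In the dense case, (3) bounds the left side by $\exp(-\frac p4\sum_i\sum_{j\in U_i}(1-\cos\theta_{ij}))$, which implies (16) because $d\ge D^2$. For (O), first write the factor of a pair as the average of $1-2p+2pe^{\mathrm i\theta_{ij}}$ and $1-2p+2pe^{\mathrm i\theta_{ji}}$.

**Step 3: separating the variables.** Let $\mathcal J$ be a sample of $\lceil\sqrt n\rceil$ independent uniform indices, and put $F_i^{\mathcal J}=|\operatorname{avg}_{j\in\mathcal J}e^{\mathrm i\theta_{ij}}|$. Since $\mathbb EF_i^{\mathcal J}\ge F_i-2/n$, Markov's inequality gives, with probability at least $3/4$,
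$$\sum_{i\in I}(1-F_i^{\mathcal J})\le4\sum_{i\in I}(1-F_i)+8.$$
With probability $1-o(1)$ we also have $|F_i^{\mathcal J}-F_i|\le\beta/2$ for all $i$, and $(u_j)_{j\in\mathcal J}$ is $R$-regular. Some sample has all these properties. Hence, for every $\xi$, the right side of (16) is at most
$$
C^n\sum_{\mathcal J}\ \prod_{i\in I\setminus\mathcal J}\omega(F_i^{\mathcal J}).
$$
The sum runs over the $e^{o(n)}$ samples on which $u$ is $R$-regular, a set that does not depend on $\xi$.

Once $(\xi_j)_{j\in\mathcal J}$ is fixed, the $i$-th factor depends only on $\xi_i$ and has the form in Lemma 8(ii). Integrate these variables first. The variables in $\mathcal J$ then cost only $e^{o(n)}$. By (4),
$$
\mathbb P(\chi_I=1\text{ and (15) holds})\le C^nh^{|I|}\le(C'h)^n,
$$
because $(n-|I|)\log(1/h)\le C(n/d)D\le Cn$.

Multiply by (14) and by the remaining factors, whose product is at most $C^n$. For small $\kappa$ and large $N$, the total is $O(e^{-n})$. ∎

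## 6. Proof of Theorem 1

From now on $\kappa$ and $N$ are fixed. By monotonicity we may assume $e^{-4D}\le\varepsilon\le1/20$. Put $\eta=2\varepsilon/n$. By (5), it suffices to bound the probability of
$$\mathcal B=\mathcal E\cap\{s_{\min}(A)\le\varepsilon\sqrt{p/n}\}.$$

Let $\mathcal M_i$ be the event $\max_{j,k}|G^{(i)}_{jk}(\mathrm i\eta_*)|\le Cd^6$. On $\mathcal B$, take a unit vector $u$ with $\|A^Tu\|=s_{\min}$, chosen to be an eigenvector in (S). We claim that, outside a negligible event, at least $\nu n$ rows $i$ satisfy
$$
|u_i|\ge\nu/\sqrt n,\quad i\text{ is heavy},\quad i\text{ has no neighbour of degree}\le2\delta d,\quad\mathcal M_i\text{ holds}. \tag{17}
$$

View $u$ as a vector on the row side, so that $\|Hu\|\le\eta\le\eta_*$. The identity $u=G(\mathrm i\eta_*)(H-\mathrm i\eta_*)u$, together with (8) and Proposition 7, gives
$$\|u\|_\infty\le C\sqrt{d^3\eta_*}\le d^8/\sqrt n.$$
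By Lemma 4 for $A^T$, the vector $u$ is spread. So the first condition holds for $2\nu n$ indices. The next two exclude at most $Cd\ell_0=o(n)$ indices. Finally, $|G_{ii}(\mathrm i\eta_*)|\ge1/2$ for all but $10\tau n$ indices, and for these (8) gives $\mathcal M_i$. In (O) with $d>\sqrt n$, Proposition 7 is not needed, since all entries of $G$ and $G^{(i)}$ are at most $1/\eta_*\le d^2$. This proves the claim.

### Models (I) and (O)

A row satisfying (17) is within $\varepsilon\sqrt p/\nu$ of the span of the other rows. By Markov's inequality and symmetry, it suffices to bound the probability that this holds for the first row $x$, together with (2), $\mathcal M_1$ and $\chi(x)=1$.

Choose a unit vector $v\in\ker A'$ depending only on $A'$. Since $H^{(1)}v=0$, the argument above gives $\|v\|_\infty\le d^8/\sqrt n$ on $\mathcal M_1$. By Lemma 4 and Proposition 9, outside a negligible event $\bar v$ is spread and not $R_*$-structured.

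Condition on such an $A'$, with degrees at most $4C_0^2d$. Then $x$ is fresh on a set on which $\bar v$ is $R_*$-regular. Apply (4) with $R=1/(\varepsilon\sqrt d)\le R_*$, and then Lemmas 5 and 8:
$$
\mathbb P\big(\chi(x)=1,\ |\langle x,\bar v\rangle|\le\varepsilon\sqrt d/\nu\big)\le C\varepsilon\sqrt d\cdot\frac C{\sqrt d}\le C\varepsilon.
$$
This proves Theorem 1 in these models, without the middle term.

### Model (S)

Let $\mathcal C_i$ be the event that $\Gamma-i$ has no isolated vertex, has at most $\ell_0$ light vertices, and has no two light vertices with a common neighbour. On $\mathcal E$, condition (17) implies $\mathcal C_i$.

Given $\Gamma-1$ satisfying $\mathcal C_1$, with probability at least $1/2$ vertex 1 is heavy and is adjacent to no light vertex of $\Gamma-1$. In that case $\mathcal C$ holds. So Proposition 7 gives, at every scale $\eta'$,
$$
\mathbb P(\mathcal C_1,\ H^{(1)}\text{ not }\eta'\text{-good})\le2\mathbb P(\mathcal C,\ \Lambda(\eta')>\tau)\le Ce^{-cn\eta'}+Ce^{-4D}. \tag{18}
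$$

**Step 1: a random real energy.** Let $E$ be independent of $A$, with Cauchy density $\eta/(\pi(E^2+\eta^2))$. For $s\ge0$, the function $e^{\mathrm isG_{ii}(z)}$ is bounded and analytic in the upper half-plane. Poisson's formula gives
$$\mathbb E_Ee^{\mathrm isG_{ii}(E)}=e^{\mathrm isG_{ii}(\mathrm i\eta)}.$$
Thus $G_{ii}(E)$ is a shifted Cauchy variable with scale $\operatorname{Im}G_{ii}(\mathrm i\eta)$, a classical fact [Le]. Under (17), this scale is at least $u_i^2/(2\eta)\ge\nu^2/(4\varepsilon)$.

Consequently, with $E$-probability at least $1/4$,
$$
|G_{ii}(E)|\ge\frac{\nu^2}{4\varepsilon},\qquad|E|\le10\eta\le\frac1n,\qquad\operatorname{dist}(E,\operatorname{spec}H^{(i)})\ge\frac\eta{20n}.
$$
Indeed, the first condition fails with probability at most $1/2$, and each of the others with probability at most $1/10$.

Now fix $E$ with $|E|\le1/n$. Let $B=(H^{(1)}-E)^{-1}$ and
$$\mathcal K=\mathcal M_1\cap\mathcal C_1\cap\{B\text{ exists},\ \|B\|\le10n^2/\varepsilon\}.$$
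This event depends only on $H^{(1)}$. By the first identity in (8), Markov's inequality, symmetry and Fubini's theorem, it suffices to bound, uniformly in $E$,
$$
P_E=\mathbb P\big(\mathcal K,\ 1\text{ heavy},\ |x^TBx|\le C\varepsilon d\big),
$$
where $x$ is the first row of $A$.

**Step 2: decoupling.** Split $\{2,\dots,n\}=U\sqcup U'$ uniformly at random with $|U'|=\lceil\gamma n\rceil$. If vertex 1 is heavy, then by Chebyshev's inequality $\chi(x_U)=\chi(x_{U'})=1$ with probability at least $1/2$. So, for some fixed splitting, (4) gives
$$
P_E\le C\varepsilon\int_{-1/\varepsilon}^{1/\varepsilon}|\varphi(t)|\,dt,\qquad\varphi(t)=\mathbb E\,\mathbf 1_{\mathcal K}\chi(x_U)\chi(x_{U'})e^{\mathrm itx^TBx/2d}. \tag{19}
$$
Let $y,y'$ be independent copies of $x_{U'}$. Put $w=B(y-y')$, extended by $w_1=0$, and $Z=\|w\|/\sqrt{dn}$. Cauchy–Schwarz in the variables $(H^{(1)},x_U)$ gives
$$
|\varphi(t)|^2\le\mathbb E\Big[\mathbf 1_{\mathcal K}\chi(y)\,\big|\mathbb E_{x_U}\chi(x_U)e^{\mathrm it\langle x_U,w\rangle/d}\big|\Big]. \tag{20}
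$$

**Step 3: the vector $w$.** At every scale $\eta'$ we have $|E|\le\eta'$, and hence $B^2\succeq\operatorname{Im}G^{(1)}(\mathrm i\eta')/(2\eta')$. Lemma 6 with $b=y'$, together with (18), gives
$$
\mathbb P\Big(\mathcal K,\ \chi(y)=1,\ Z^2\le\frac{c_1}{2n\eta'}\Big)\le Ce^{-cn\eta'}+Ce^{-4D}. \tag{21}
$$
Let $\mathcal G$ be the part of $\mathcal K\cap\{\chi(y)=1\}$ on which $Z^2>c_1/(2n\eta_*)$ and $\bar w$ is spread and not $R_*$-structured. We check that the remaining part is negligible.

By (21) and Chernoff's bound, we may assume the lower bound on $Z$ and $\|y-y'\|_1\le Cd$. Then $\|w\|\ge c\sqrt{dn}/D$. We have
$$w=G^{(1)}(\mathrm i\eta_*)\big(y-y'+(E-\mathrm i\eta_*)w\big).$$
On $\mathcal M_1$ this gives
$$\|w\|_\infty\le Cd^7+C\sqrt{d^6\eta_*}\,\|w\|\le d^8\|w\|/\sqrt n.$$
Also $A'w=\sigma(y-y')+\sigma E(w_2,\dots,w_n)$, so $\|A'w\|=o(\sqrt d\,\|w\|)$. Lemma 4 and Proposition 9, the latter applied conditionally on $y,y'$, complete the check.

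Summing (21) over the scales $\eta'\le\eta_*$ gives
$$
\mathbb E\mathbf 1_{\mathcal G}Z^{-4}\le C. \tag{22}
$$

**Step 4: integration.** We have $tw/d=(tZ/\sqrt d)\,\bar w$. On $\mathcal G$, for $|t|\le1/\varepsilon$,
$$|t|Z/\sqrt d\le10n^2/\varepsilon^2\le R_*.$$
By Lemmas 5 and 8, the modulus of the inner expectation in (20) is then at most
$$
2e^{-ct^2Z^2}+2e^{-cd}\,\mathbf 1\{tZ/\sqrt d\in S_w\}+2e^{-15D},
$$
where $S_w$ is a set of measure at most $2N$.

Put $g(t)=\mathbb P(\mathcal G,\ tZ/\sqrt d\in S_w)$. By (22),
$$
\mathbb E\mathbf 1_{\mathcal G}e^{-ct^2Z^2}\le C\min(1,t^{-4}),\qquad\int g\le2N\sqrt d\ \mathbb E\mathbf 1_{\mathcal G}Z^{-1}\le C\sqrt d.
$$
Therefore
$$|\varphi(t)|\le C\min(1,t^{-2})+Ce^{-cd}\sqrt{g(t)}+Ce^{-2D}.$$
Insert this in (19) and apply Cauchy–Schwarz to the middle term. We obtain
$$
P_E\le C\varepsilon+C\sqrt\varepsilon\,d^{1/4}e^{-cd}+Ce^{-2D}.
$$
This proves Theorem 1. ∎

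### Proof of Corollary 3

Take $\alpha=1/2$. If $np\ge\log(1/p)$, then $D\ge0.9\log n$ for large $n$, so $ne^{-3D/2}\le e^{-D/3}$. Also (2) gives $s_2(A)\le C_0\sqrt d$. Part (a) now follows from Theorem 1.

For (b), if $np\le\log(1/p)$ then $\mathbb P(\Omega_0)\to1$ by [BR], and there is nothing to prove. Otherwise, let $Y$ count the zero rows. Then $\mu=\mathbb EY=(1+o(1))ne^{-d}$ and $\mathbb EY(Y-1)=(1+o(1))\mu^2$. The second moment inequality gives
$$\mathbb P(\Omega_0)\ge(1-o(1))\frac{\mu}{1+\mu}.$$
Theorem 1 with $\varepsilon=0$ yields
$$\mathbb P(\det A=0,\ \Omega_0^c)\le Cne^{-3d/2}=o(\mathbb P(\Omega_0)).$$
In (S) we also have $\mathbb P(\Omega_0)\le\mu=n(1-p)^{n-1}$, and $\mu\to0$ when $np-\log n\to\infty$. This gives the last assertion. ∎
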